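\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Erd\H{o}s discrepancy in $L^1$ and Banach lattices]{The Erd\H{o}s discrepancy problem\\ in $L^1$ spaces and Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tao proved that a sequence of unit vectors in a Hilbert space has unbounded sums along homogeneous arithmetic progressions. We prove the same for unit vectors in $L^1$, in every Banach lattice of finite cotype, and in the predual of every von Neumann algebra. For Banach lattices, the finite form of the statement is equivalent to finite cotype. In the scale of $L^p$ spaces it holds exactly when $p \geq 1$, and it fails in weak $L^1$. The proof uses a martingale attached to a random progression, and requires no information about multiplicative functions.
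\end{abstract}

\maketitle

\section{Introduction}
\label{intro:section}

The \emph{discrepancy} of a sequence $f : \NN = \{1,2,\ldots\} \to X$ in a normed or quasi-normed space is
\[
 \disc(f) = \sup_{k, d \in \NN} \Big\| \sum_{j=1}^k f(jd) \Big\|,
\]
the size of its largest sum along a homogeneous progression $\{d, 2d, \ldots, kd\}$. Finite sequences are padded with zeros. Say that $X$ has the \emph{discrepancy property} if for every $C$ there is an $N$ such that $\disc(f) > C$ whenever $f : \{1, \ldots, N\} \to X$ satisfies $\|f(n)\| \geq 1$ for all $n \leq N$. In such a space, every infinite sequence of unit vectors has infinite discrepancy. The property passes to subspaces and to isomorphic spaces.

Erd\H{o}s \cite{erdos} asked whether every sequence of signs has infinite discrepancy. The Polymath5 project studied the question together with its vector-valued form (see Gowers \cite{gowers}), and Tao \cite{tao} settled both. By compactness, his result can be stated as follows.

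\begin{theorem}
\label{tao:thm}
Every Hilbert space has the discrepancy property.
\end{theorem}

Some hypothesis on the norm is needed, since the unit vector basis of $c_0$ has discrepancy $1$. This raises the problem of deciding which spaces have the property. The simplest obstruction is the presence of uniformly isomorphic copies of the spaces $\ell_\infty^N$. By the Maurey--Pisier theorem \cite{maurey:pisier}, this obstruction is absent exactly when $X$ has \emph{finite cotype}, meaning that for some $q < \infty$ and some $K$,
\[
 \Big(\sum_k \|y_k\|^q\Big)^{1/q} \leq K \, \EE \Big\| \sum_k \pm y_k \Big\|
\]
for all finite families $(y_k)$, where the signs are independent and uniform. To our knowledge the problem has been open even for $\ell^1$. Our main result solves it for all Banach lattices.

\begin{theorem}
\label{lattice:thm}
A Banach lattice has the discrepancy property if and only if it has finite cotype. In particular, $L^p(\mu)$ has the property for every measure $\mu$ and every $1 \leq p < \infty$.
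\end{theorem}

The case $p = 1$ has a noncommutative extension, which covers the trace class and the dual of every $C^*$-algebra.

\begin{theorem}
\label{nc:thm}
The predual of every von Neumann algebra has the discrepancy property.
\end{theorem}

The space $L^1$ lies exactly on the boundary of what is true. The next theorem makes this precise, and restates the result as an inequality for scalar sequences.

\begin{theorem}
\label{moment:thm}
For $0 < p < \infty$, the following are equivalent:
\begin{enumerate}
 \item $p \geq 1$.
 \item $L^p[0,1]$ has the discrepancy property.
 \item For every $\varepsilon > 0$ there are a random positive integer $n$ and a random homogeneous progression $P$, each with finitely many values, such that
 \[
  \EE |\phi(n)|^p \leq \varepsilon \, \EE \Big| \sum_{k \in P} \phi(k) \Big|^p
  \quad \text{for every } \phi : \NN \to \RR.
 \]
\end{enumerate}
\end{theorem}

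\noindent For $p = 2$, statement (3) is the quadratic form version of Theorem~\ref{tao:thm} found by Polymath5 \cite{gowers,tao}.

Tao's proof begins with a reduction, due to Polymath5, to random completely multiplicative functions. It continues with his theorem on their correlations \cite{tao:elliott}, which rests on work of Matom\"aki and Radziwi\l\l\ \cite{mr}. The reduction uses Plancherel's identity, and so is tied to Hilbert space. We work instead with the sum of $f$ along one carefully chosen random progression. Revealing the progression in stages gives a bounded martingale, and many increments of this martingale are close to single values of $f$, up to a factor $\pm 1/2$. That independent choices at separate scales should each add to the discrepancy is familiar from the example of Borwein, Choi, and Coons \cite{bcc} and its variants in \cite{tao}. The use of martingales as a substitute for orthogonality goes back to Pisier \cite{pisier}.

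In a uniformly convex space such a martingale would finish the proof, but bounded martingales in $L^1$ can have arbitrarily many large increments. We therefore use the construction twice. The first use shows that, near a highly divisible integer $x$, the values $f(x + jd)$ are almost disjoint from $f(x)$ for most choices of $d$. The second adds up the resulting disjoint increments. This division of labor is in the spirit of Kadec and Pe\l czy\'nski's dichotomy \cite{kadec:pelczynski} between uniformly integrable and almost disjoint sequences. We do not use Theorem~\ref{tao:thm} at any point.

Section~\ref{progression:section} constructs the random progression. Section~\ref{inequality:section} derives Theorem~\ref{nc:thm} and the main direction of Theorem~\ref{lattice:thm} from two geometric lemmas, and Section~\ref{lemmas:section} proves those lemmas. Section~\ref{averaged:section} contains averaged forms of the results. The counterexamples that complete Theorems~\ref{lattice:thm} and \ref{moment:thm} are in Section~\ref{counter:section}, and Section~\ref{questions:section} lists what remains open.

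\section{A random progression}
\label{progression:section}

We regard all Banach spaces as real, and extend every sequence by zero to the integers $n \leq 0$. For $Q \in \NN$, put
\[
 \Delta_Q(f) = \sup \Big\{ \Big\| \sum_{j=a}^{b} f(jd) \Big\| : d \in \NN, \ d \mid Q, \ a, b \in \ZZ, \ a \leq b \Big\}.
\]
Then $\sup_n \|f(n)\| \leq \Delta_Q(f) \leq 2 \disc(f)$. A \emph{test} is a pair $(n, Q)$, where $n$ is a random positive integer with finitely many values and $Q \in \NN$.

Fix $m \in \NN$. For $i = m, m-1, \ldots, 1$, in this order, do the following:
\begin{enumerate}
 \item Put $H_i = 2 R_{i+1} \cdots R_m$, so that $H_m = 2$.
 \item Choose a test $(n_i, Q_i)$, which may depend on $H_i$.
 \item Choose $R_i \in \NN$ divisible by $H_i! \, Q_i$ and by every possible value of $2 n_i$.
\end{enumerate}
The tests will be specified each time we use the construction. Let $\sigma_1, \ldots, \sigma_m$ be uniform random signs, and take all the variables $n_i$ and $\sigma_i$ to be independent. Define
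\[
 R = R_1 \cdots R_m, \qquad d = n_1 \cdots n_m, \qquad h_i = n_1 \cdots n_{i-1} R_i \cdots R_m \quad (1 \leq i \leq m+1),
\]
so that $h_1 = R$ and $h_{m+1} = d$. Finally, let
\[
 x_1 = R, \qquad x_{i+1} = x_i + \sigma_i h_{i+1} \quad (1 \leq i \leq m).
\]
Each $h_{i+1}$ divides $h_i$ and is at most $h_i/2$. Hence $x_i$ is positive, and $h_i$ divides both $x_i$ and $R$.

Given $f : \NN \to X$, write $S(x) = \sum_{1 \leq j \leq x/d} f(jd)$ and $Z = S(x_{m+1})$. Since $d \mid R$, we have $\|Z\| \leq \Delta_R(f)$. For $1 \leq i \leq m$ and $j \in \ZZ$, put
\[
 u_i = f(x_i), \qquad c_i = S(x_i) - \tfrac12 u_i, \qquad v_{i,j} = f(x_i + jd).
\]
Note that $x_i$ and $u_i$ depend only on the variables $n_l, \sigma_l$ with $l < i$, and that $c_i$ and $v_{i,j}$ do not depend on $\sigma_i, \ldots, \sigma_m$.

\begin{lemma}
\label{decomposition:lemma}
Suppose $\Delta_R(f) \leq 1$, and let $1 \leq i \leq m$.
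\begin{enumerate}
 \item We have
 \[
  Z = c_i + \tfrac12 \sigma_i u_i + w_i, \qquad w_i = \sigma_i \sum_{j=1}^{\ell_i} v_{i, \sigma_i j},
 \]
 where $0 \leq \ell_i \leq H_i$ and $\ell_i$ does not depend on $n_i$.
 \item Let $0 < |j| \leq H_i$, and fix all the variables other than $n_i$. Then $v_{i,j} = g(n_i)$ for a sequence $g$ with $\Delta_{Q_i}(g) \leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_{m+1} - x_i = \sum_{l=i}^m \sigma_l h_{l+1} = \sigma_i \ell d$, where
\[
 \ell = \sigma_i \sum_{l=i}^m \sigma_l \prod_{r > l} \frac{R_r}{n_r}.
\]
This integer does not depend on $n_i$. As each $h_{l+1}$ is at most half of $h_l$, it satisfies $1 \leq \ell < 2h_{i+1}/d \leq H_i$. If $\sigma_i = 1$, then $Z = S(x_i) + \sum_{j=1}^{\ell} v_{i,j}$. If $\sigma_i = -1$, then $Z = S(x_i) - u_i - \sum_{j=1}^{\ell-1} v_{i,-j}$. This proves (1).

For (2), let $b = d/n_i$ be the product of the other $n_l$, and set $g(k) = f(x_i + kjb)$ for $k \in \NN$. Suppose $e \mid Q_i$. Then $e|j|b$ divides $R_i b$, which divides $h_i$, which in turn divides both $x_i$ and $R$. So a sum of $g$ over consecutive multiples of $e$ is a sum of $f$ over consecutive multiples of $e|j|b$, a divisor of $R$. It therefore has norm at most $1$.
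\end{proof}

For a convex function $F : X \to \RR$ and $v \in X$, define
\[
 \omega_F(v) = \inf_{\|a\| \leq 1} \Big( \tfrac12 F(a + \tfrac12 v) + \tfrac12 F(a - \tfrac12 v) - F(a) \Big) \geq 0.
\]
Thus $\omega_F(v)$ is small when $F$ is nearly affine on some translate of the segment $[0,v]$ centered in the unit ball. The first use of the construction shows that this happens for most values of a sequence of bounded discrepancy, whatever $X$ and $F$ may be.

\begin{theorem}
\label{flat:thm}
For every $\varepsilon > 0$ there is a test $(n, Q)$ such that
\[
 \EE \, \omega_F(f(n)) \leq \varepsilon
\]
for every Banach space $X$, every convex $1$-Lipschitz function $F : X \to \RR$, and every $f : \NN \to X$ with $\Delta_Q(f) \leq 1$.
\end{theorem}

\begin{proof}
Carry out the construction with $m \geq 4/\varepsilon$, taking $Q_i = 1$ and $n_i$ uniform on $\{1, \ldots, mH_i\}$. Suppose $\Delta_R(f) \leq 1$. By Lemma~\ref{decomposition:lemma}(2), for $0 < |j| \leq H_i$ the average of $v_{i,j}$ over $n_i$ has norm at most $1/(mH_i)$. Since $\ell_i \leq H_i$ does not depend on $n_i$, the average of $w_i$ over $n_i$ has norm at most $1/m$.

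Let $\cF_i$ be the $\sigma$-algebra generated by the $n_l, \sigma_l$ with $l < i$, and let $\cG_i$ be generated by $\cF_i$ and $\sigma_i$. Then $\cF_i \subseteq \cG_i \subseteq \cF_{i+1}$. Put
\[
 A_i = \EE(Z \mid \cF_i), \qquad B_i = \EE(Z \mid \cG_i), \qquad r_i = \EE(w_i \mid \cG_i).
\]
We have $\|A_i\| \leq 1$, and $\|r_i\| \leq 1/m$ because $\cG_i$ does not involve $n_i$. Since $c_i$ does not depend on $\sigma_i$, Lemma~\ref{decomposition:lemma}(1) gives $B_i = \EE(c_i \mid \cF_i) + \frac12 \sigma_i u_i + r_i$. Subtracting the conditional expectation on $\cF_i$, we obtain
\[
 \| B_i - A_i - \tfrac12 \sigma_i u_i \| \leq 2/m.
\]
Both $A_i$ and $u_i$ are $\cF_i$-measurable, and $\sigma_i$ is independent of $\cF_i$. By Jensen's inequality and the Lipschitz condition,
\begin{align*}
 \EE F(A_{i+1}) \geq \EE F(B_i) & \geq \EE F(A_i + \tfrac12 \sigma_i u_i) - 2/m \\
 & \geq \EE F(A_i) + \EE \, \omega_F(u_i) - 2/m.
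\end{align*}
Summing over $i$ yields
\[
 \sum_{i=1}^m \EE \, \omega_F(u_i) \leq \EE F(A_{m+1}) - \EE F(A_1) + 2 \leq 4.
\]
So we can take $Q = R$ and $n = x_I$, where $I$ is uniform on $\{1, \ldots, m\}$ and independent of everything else.
\end{proof}

As an illustration, let $F(a) = \|a\|^2/4$ for $\|a\| \leq 2$ and $F(a) = \|a\| - 1$ otherwise. In a Hilbert space, $\omega_F(v) = \|v\|^2/16$ on the unit ball, and Theorem~\ref{tao:thm} follows. The same $F$ serves in any uniformly convex space. No choice of $F$ can serve in this way in $L^1$, whose unit ball contains an infinite separated dyadic tree.

\section{The discrepancy inequality}
\label{inequality:section}

In $L^1$ we will let $F$ depend on a given vector $u$, and arrange that $F$ can be nearly affine only in directions that are almost disjoint from $u$. The following definition isolates what we need.

Let $1 \leq q < \infty$. Say that $X$ \emph{splits with exponent $q$} if for all $\eta > 0$ and $s \in \NN$ there is a $\delta > 0$ with the following property. For each $u$ in the unit ball there is a convex $1$-Lipschitz function $F_u : X \to \RR$ such that, whenever $v_1, \ldots, v_s$ lie in the unit ball and $\omega_{F_u}(v_k) < \delta$ for all $k$, there are linear maps $P, P' : X \to X$ satisfying
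\begin{equation}
\label{eq:split}
 \|Pz\|^q + \|P'z\|^q \leq \|z\|^q \quad \text{for all } z \in X,
\end{equation}
and
\begin{equation}
\label{eq:separate}
 \|u - Pu\| \leq \eta, \qquad \|Pv_k\| \leq \eta, \qquad \|v_k - P'v_k\| \leq \eta \quad (1 \leq k \leq s).
\end{equation}

\begin{theorem}
\label{main:thm}
Suppose $X$ splits with some exponent $q$. Then for every $\varepsilon > 0$ there is a test $(n, Q)$ such that
\[
 \EE \|f(n)\| \leq \varepsilon \, \Delta_Q(f) \quad \text{for every } f : \NN \to X.
\]
Consequently, $X$ has the discrepancy property.
\end{theorem}

\begin{proof}
Fix $m$ with $2(3/m)^{1/q} \leq \varepsilon$, and put $\tau = 1/(2qm)$. We carry out the construction of Section~\ref{progression:section} with the following tests. Given $H_i$, let $\delta_i$ be the number provided by the splitting property for
\[
 \eta_i = \tau/(H_i + 1), \qquad s_i = 2H_i.
\]
Let $(n_i, Q_i)$ be the test provided by Theorem~\ref{flat:thm} for the value $\delta_i/(2mH_i)$.

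By homogeneity it suffices to consider $f$ with $\Delta_R(f) \leq 1$. Let $F_i$ be the function $F_{u_i}$ for the parameters $\eta_i$ and $s_i$, and let $G_i$ be the event that
\[
 \omega_{F_i}(v_{i,j}) < \delta_i \quad \text{whenever } 0 < |j| \leq H_i.
\]
The function $F_i$ does not depend on $n_i$. So we may fix the other variables and apply Theorem~\ref{flat:thm} to the sequences $g$ of Lemma~\ref{decomposition:lemma}(2). By Markov's inequality and a union bound over $j$, the event $G_i$ fails with probability at most $1/m$. It does not depend on $\sigma_i, \ldots, \sigma_m$.

Write $\EE_i$ for the average over $\sigma_i, \ldots, \sigma_m$ with all other variables fixed, and define
\[
 V_i = \inf_{b \in X} \big( \EE_i \|Z - b\|^q \big)^{1/q} \qquad (1 \leq i \leq m+1).
\]
Then $0 \leq V_i \leq 1$. Moreover $V_i^q \geq \EE_i V_{i+1}^q$, since in $V_{i+1}$ the vector $b$ is allowed to depend on $\sigma_i$. We claim that on $G_i$ this improves to
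\begin{equation}
\label{eq:increment}
 V_i^q \geq \EE_i V_{i+1}^q + 2^{-q} \|u_i\|^q - 1/m.
\end{equation}

To prove the claim, fix values of the variables other than $\sigma_i, \ldots, \sigma_m$ for which $G_i$ holds. Let $P$ and $P'$ be the maps associated with $u_i$ and the $2H_i$ vectors $v_{i,j}$, $0 < |j| \leq H_i$. By Lemma~\ref{decomposition:lemma}(1) and \eqref{eq:separate}, for all values of the remaining signs,
\[
 \|Pw_i\| \leq H_i \eta_i, \qquad \|w_i - P'w_i\| \leq H_i \eta_i.
\]
Let $b \in X$. We bound $P(Z-b)$ and $P'(Z-b)$ from below in turn, using the inequality $\max(t - \tau, 0)^q \geq t^q - q\tau$ for $0 \leq t \leq 1$.

First, $P(Z - b)$ is within $\tau$ of $P(c_i - b) + \frac12 \sigma_i u_i$, and $P(c_i - b)$ is a fixed vector. Averaging over $\sigma_i$ and using the triangle inequality gives $\EE_i \|P(Z-b)\| \geq \frac12 \|u_i\| - \tau$. Hence
\[
 \EE_i \|P(Z - b)\|^q \geq 2^{-q} \|u_i\|^q - q\tau.
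\]
Second, put $a = c_i + \frac12 \sigma_i u_i$ and $b' = a - P'(a - b)$. Since $Z = a + w_i$, we have
\[
 P'(Z - b) = (Z - b') - (w_i - P'w_i).
\]
The vector $b'$ does not depend on $\sigma_{i+1}, \ldots, \sigma_m$. So Minkowski's inequality gives $(\EE_{i+1} \|P'(Z-b)\|^q)^{1/q} \geq V_{i+1} - \tau$, and hence
\[
 \EE_i \|P'(Z - b)\|^q \geq \EE_i V_{i+1}^q - q\tau.
\]
Add the two estimates, apply \eqref{eq:split}, and take the infimum over $b$. As $2q\tau = 1/m$, this proves \eqref{eq:increment}.

Taking expectations and allowing for the failure of $G_i$, we get
\[
 \EE V_i^q \geq \EE V_{i+1}^q + 2^{-q} \, \EE \|u_i\|^q - 2/m.
\]
Summing over $i$ gives $\sum_i \EE \|u_i\|^q \leq 3 \cdot 2^q$. Take $Q = R$ and $n = x_I$, with $I$ uniform on $\{1, \ldots, m\}$ and independent of everything else. Then $\EE \|f(n)\| \leq 2(3/m)^{1/q} \leq \varepsilon$, as desired.

Finally, let $N$ be the largest value of $n$. If $\|f(k)\| \geq 1$ for all $k \leq N$, then $1 \leq \varepsilon \Delta_Q(f) \leq 2\varepsilon \disc(f)$. So $X$ has the discrepancy property.
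\end{proof}

It remains to verify the splitting property. For a von Neumann algebra $\cM$, we identify the predual with Haagerup's space $L^1(\cM)$ \cite{haagerup,pisier:xu}, and write $L^1(\cM)_{\mathrm{sa}}$ for its self-adjoint part. The following two lemmas are proved in Section~\ref{lemmas:section}.

\begin{lemma}
\label{lattice:lemma}
Let $X$ be a real Banach lattice in which
\begin{equation}
\label{eq:monotone}
 \|y + z\|^q \geq \|y\|^q + \|z\|^q \quad \text{for all } y, z \geq 0.
\end{equation}
Then $X$ splits with exponent $q$.
\end{lemma}

\begin{lemma}
\label{nc:lemma}
For every von Neumann algebra $\cM$, the space $L^1(\cM)_{\mathrm{sa}}$ splits with exponent $1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{nc:thm} and of the ``if'' direction of Theorem~\ref{lattice:thm}]
Let $X$ be a Banach lattice of finite cotype. We may assume that $X$ is real, since a complex lattice is isomorphic, as a real space, to the square of its real part. Applied to disjoint vectors, the cotype inequality is a lower $q_0$-estimate for some finite $q_0$. By \cite[Theorem 1.f.7]{lt}, $X$ is then $q$-concave for every $q > q_0$. By \cite[Proposition 1.d.8]{lt}, it has an equivalent lattice norm whose $q$-concavity constant is $1$. In that norm, for $y, z \geq 0$,
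\[
 \|y\|^q + \|z\|^q \leq \| (y^q + z^q)^{1/q} \|^q \leq \|y + z\|^q.
\]
So Lemma~\ref{lattice:lemma} and Theorem~\ref{main:thm} apply.

Taking real and imaginary parts shows that $L^1(\cM)$ is isomorphic, as a real space, to $L^1(\cM \oplus \cM)_{\mathrm{sa}}$. So Theorem~\ref{nc:thm} follows from Lemma~\ref{nc:lemma} and Theorem~\ref{main:thm}.
\end{proof}

\section{The splitting lemmas}
\label{lemmas:section}

Both proofs use a function modeled on $\int \sqrt{u^2 + a^2}$. The integrand is strictly convex in $a$ wherever $u \neq 0$, and quantitatively so unless $|a|$ is much larger than $|u|$. When $\|a\| \leq 1$, the exceptional region carries little of the mass of $u$.

\begin{proof}[Proof of Lemma~\ref{lattice:lemma}]
We begin with real numbers $u, a, v$. Let $\varphi(t) = \sqrt{u^2 + t^2}$ and
\[
 D = \tfrac12 \varphi(a + \tfrac12 v) + \tfrac12 \varphi(a - \tfrac12 v) - \varphi(a) \geq 0.
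\]
We claim that for every $\tau > 0$,
\begin{equation}
\label{eq:scalar}
 \min(|u|, |v|) \leq \tau (2|u| + |a|) + 8 \tau^{-3} D.
\end{equation}
Put $z = \min(|u|,|v|)$ and $\rho = 2|u| + |a|$. We may assume $z > \tau\rho$. On the interval $|t - a| \leq z/2$ we have $\varphi(t) \leq \rho$, so $\varphi''(t) = u^2/\varphi(t)^3 \geq z^2/\rho^3$. By convexity, $D$ does not increase when $v$ is replaced by $z$. Hence $D \geq z^4/(8\rho^3) \geq \tau^3 z/8$, which proves \eqref{eq:scalar}.

By Krivine's functional calculus \cite[Theorem 1.d.1]{lt}, continuous expressions that are positively homogeneous of degree one make sense in any Banach lattice, and inequalities between them remain valid there. In particular, \eqref{eq:scalar} holds for $u, a, v \in X$.

Now let $u \in X$ with $\|u\| \leq 1$. Choose a positive functional $u^*$ with $\|u^*\| \leq 1$ and $u^*(|u|) = \|u\|$, and define
\[
 F_u(a) = u^*\big( \sqrt{u^2 + a^2} \, \big).
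\]
This function is convex and $1$-Lipschitz. Suppose $\omega_{F_u}(v) < \delta$, so that $u^*(D) < \delta$ for some $a$ in the unit ball. Put $z = |u| \wedge |v|$. Applying $u^*$ to \eqref{eq:scalar} with $\tau = \delta^{1/4}$ gives $u^*(z) \leq 11 \delta^{1/4}$. By \eqref{eq:monotone},
\[
 \|z\|^q \leq \|u\|^q - \big\| |u| - z \big\|^q \leq \|u\|^q - \big( \|u\| - u^*(z) \big)^q \leq q \, u^*(z) \leq 11 q \delta^{1/4}.
\]

Given $\eta$ and $s$, choose $\delta$ with $s (11 q \delta^{1/4})^{1/q} \leq \eta$. Suppose $\omega_{F_u}(v_k) < \delta$ for $1 \leq k \leq s$, and let $W = \sum_k |v_k|$. Then
\[
 \big\| |u| \wedge W \big\| \leq \sum_k \big\| |u| \wedge |v_k| \big\| \leq \eta.
\]
By \eqref{eq:monotone}, every norm-bounded increasing sequence of positive elements is Cauchy. So $X$ is $\sigma$-order complete, and every principal band is the range of a band projection. Let $P$ be the projection onto the band generated by $(|u| - W)_+$, and let $P' = I - P$. Since $|z| = |Pz| + |P'z|$ for every $z$, \eqref{eq:split} follows from \eqref{eq:monotone}. We also have $P(|u| - W) \geq 0$ and $P'(|u| - W) \leq 0$, whence
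\[
 |v_k - P'v_k| = |Pv_k| \leq PW \leq |u| \wedge W, \qquad |u - Pu| = P'|u| \leq |u| \wedge W.
\]
This gives \eqref{eq:separate}.
\end{proof}

In the second proof we use only the polar decomposition, H\"older's inequality, and the trace $\tr$ on $L^1(\cM)$, for which $\|z\|_1 = \tr |z|$; see \cite{pisier:xu}. For the trace class these have their usual meaning. We write $[z_1 ; z_2]$ for a column with entries $z_1, z_2$, viewed as a $2 \times 2$ matrix whose second column is zero. Its norm in $L^1(M_2(\cM))$ is $\tr (z_1^* z_1 + z_2^* z_2)^{1/2}$, which lies between $\max(\|z_1\|_1, \|z_2\|_1)$ and $\|z_1\|_1 + \|z_2\|_1$.

\begin{proof}[Proof of Lemma~\ref{nc:lemma}]
Given $\eta$ and $s$, put $\tau = \eta^2/16$ and $\lambda = 8s/(\tau \eta^2)$. Choose $\delta > 0$ so small that
\[
 \kappa = 2 \sqrt{\delta(\lambda + 2)} \leq \eta/16.
\]
For $u$ in the unit ball, let $\rho = |u|$ and define $F_u(a) = \| [\lambda \rho ; a] \|_1$. This function is convex and $1$-Lipschitz.

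We first show that if $v$ lies in the unit ball and $\omega_{F_u}(v) < \delta$, then there is a $y \in \cM$ with
\begin{equation}
\label{eq:y}
 0 \leq y \leq 1, \qquad \tr((1-y)\rho) \leq 2/\lambda, \qquad \|vy\|_1 \leq 4\kappa.
\end{equation}
Choose $a$ in the unit ball such that the columns $A = [\lambda\rho ; a]$ and $A_\pm = [\lambda \rho ; a \pm \frac12 v]$ satisfy
\[
 \|A_+\|_1 + \|A_-\|_1 - 2\|A\|_1 < 2\delta.
\]
Let $A = T|A|$ and $A_\pm = T_\pm |A_\pm|$ be the polar decompositions, and write $T = [T_1 ; T_2]$. We take $y = T_1^* T_1$.

By the Cauchy--Schwarz inequality, $|\tr(T_1^* \rho)| \leq \frac12(\tr \rho + \tr(y\rho))$. Therefore
\[
 \lambda \tr \rho \leq \|A\|_1 = \lambda \re \tr(T_1^* \rho) + \re \tr(T_2^* a) \leq \tfrac{\lambda}{2} \big( \tr \rho + \tr(y\rho) \big) + 1,
\]
which is the second assertion of \eqref{eq:y}.

For the third, note that the numbers $\gamma_\pm = \|A_\pm\|_1 - \re \tr(T^* A_\pm)$ are nonnegative and have sum less than $2\delta$. Expanding the square, we find
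\[
 \big\| (T_\pm - T) |A_\pm|^{1/2} \big\|_2^2 \leq 2\gamma_\pm \leq 4\delta.
\]
Since $\|A_\pm\|_1 \leq \lambda + 2$, H\"older's inequality gives $\| A_\pm - T|A_\pm| \|_1 \leq \kappa$. Put $\Gamma = |A_+| - |A_-|$. As $A_+ - A_- = [0 ; v]$, subtraction yields
\[
 \|T_1 \Gamma\|_1 \leq 2\kappa, \qquad \|v - T_2 \Gamma\|_1 \leq 2\kappa.
\]
Because $\Gamma$ is self-adjoint, $\|\Gamma T_1^*\|_1 \leq 2\kappa$ as well. Hence
\[
 \|vy\|_1 \leq \|v T_1^*\|_1 \leq \|T_2 \Gamma T_1^*\|_1 + 2\kappa \leq 4\kappa,
\]
and \eqref{eq:y} is proved.

Now let $v_1, \ldots, v_s$ be as in the definition of splitting, and let $y_k$ satisfy \eqref{eq:y} for $v_k$. Put $Y = \sum_k (1 - y_k)$, and let $e$ be the spectral projection of $Y$ for the interval $[0, \tau]$. From $1 - e \leq Y/\tau$ we get
\[
 \|u(1-e)\|_1 \leq \|\rho^{1/2}\|_2 \, \|\rho^{1/2}(1-e)\|_2 \leq \Big( \frac{2s}{\lambda\tau} \Big)^{1/2} = \frac{\eta}{2}.
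\]
From $e(1-y_k)^2 e \leq eYe \leq \tau$ we get
\[
 \|v_k e\|_1 \leq \|v_k y_k\|_1 + \|(1 - y_k)e\|_\infty \leq 4\kappa + \sqrt{\tau} \leq \frac{\eta}{2}.
\]
Define $Pz = eze$ and $P'z = (1-e)z(1-e)$. We have
\[
 u - Pu = u(1-e) + (1-e)ue, \qquad v_k - P'v_k = v_k e + e v_k (1-e).
\]
Since $u$ and the $v_k$ are self-adjoint, the last two estimates give \eqref{eq:separate}. Finally, $Pz$ and $P'z$ have orthogonal supports, so with the unitary $U = 2e - 1$,
\[
 \|Pz\|_1 + \|P'z\|_1 = \|Pz + P'z\|_1 = \tfrac12 \|z + UzU\|_1 \leq \|z\|_1.
\]
This is \eqref{eq:split} with $q = 1$.
\end{proof}

\section{Averaged inequalities}
\label{averaged:section}

The inequality of Theorem~\ref{main:thm} passes to isomorphic spaces, so it holds in every space covered by Theorems~\ref{lattice:thm} and \ref{nc:thm}. Averaging it over dilations, as in the Polymath5 reduction \cite[Section 2]{tao}, shows that a sequence of bounded discrepancy is small at most highly divisible integers. Let $\Phi_k$ be the set of divisors of $\prod_{p \leq k} p^k$, where $p$ ranges over primes.

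\begin{corollary}
\label{density:cor}
Let $X$ be a Banach lattice of finite cotype or the predual of a von Neumann algebra. If $f : \NN \to X$ has finite discrepancy, then
\[
 \lim_{k \to \infty} \frac{1}{|\Phi_k|} \sum_{z \in \Phi_k} \|f(z)\| = 0.
\]
\end{corollary}

\begin{proof}
Given $\varepsilon$, take the test $(n,Q)$ of Theorem~\ref{main:thm}. For each $z$, the sequence $r \mapsto f(zr)$ has discrepancy at most $\disc(f)$, so $\EE \|f(zn)\| \leq 2\varepsilon \disc(f)$. Average this over $z \in \Phi_k$. For each of the finitely many values $r$ of $n$, we have $|r\Phi_k \setminus \Phi_k| = o(|\Phi_k|)$. Since $f$ is bounded, the upper limit of the averages in the statement is at most $2\varepsilon \disc(f)$.
\end{proof}

\begin{proof}[Proof of the implications $(1) \Rightarrow (3) \Rightarrow (2)$ in Theorem~\ref{moment:thm}]
Let $p \geq 1$ and $\varepsilon > 0$. Apply Theorem~\ref{main:thm} to $\ell^p$, and use the bound $\|f(n)\| \leq 2\disc(f)$. This gives a random integer $n$, with largest value $N$, such that every $f : \{1, \ldots, N\} \to \ell^p$ satisfies
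\begin{equation}
\label{eq:max}
 \EE \|f(n)\|^p \leq \varepsilon \max_{P \in \cP} \Big\| \sum_{k \in P} f(k) \Big\|^p.
\end{equation}
Here $\cP$ is the set of homogeneous progressions in $\{1, \ldots, N\}$. To each scalar sequence $\phi$ associate the vector
\[
 \gamma(\phi) = \Big( \varepsilon \Big| \sum_{k \in P} \phi(k) \Big|^p - \EE|\phi(n)|^p \Big)_{P \in \cP} \in \RR^{\cP}.
\]
Every finite convex combination $\sum_r t_r \gamma(\phi_r)$ has a nonnegative coordinate, by \eqref{eq:max} applied to $f = (t_r^{1/p} \phi_r)_r$. So the convex hull of the vectors $\gamma(\phi)$ misses the open negative orthant. Separating these two convex sets produces a probability vector $\nu$ on $\cP$ with $\langle \nu, \gamma(\phi) \rangle \geq 0$ for every $\phi$. This is (3).

Now assume (3), and let $N$ bound $n$ and the elements of $P$. Given $f : \{1, \ldots, N\} \to L^p[0,1]$, apply (3) at each point of $[0,1]$ and integrate. The result is $\EE \|f(n)\|_p^p \leq \varepsilon \disc(f)^p$, which gives (2).
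\end{proof}

\section{Counterexamples}
\label{counter:section}

Two examples show that our hypotheses cannot be weakened.

\begin{proof}[Proof of the ``only if'' direction of Theorem~\ref{lattice:thm}]
Suppose that $X$ does not have finite cotype. By the Maurey--Pisier theorem \cite{maurey:pisier}, for every $N$ there are vectors $e_1, \ldots, e_N$ in $X$ such that
\[
 \max_n |t_n| \leq \Big\| \sum_{n \leq N} t_n e_n \Big\| \leq 2 \max_n |t_n|
\]
for all scalars $t_n$. The sequence $f(n) = e_n$ has $\|f(n)\| \geq 1$ and $\disc(f) \leq 2$.
\end{proof}

\begin{proof}[Proof of the implication $(2) \Rightarrow (1)$ in Theorem~\ref{moment:thm}]
Let $f(n)$ be the function $\theta \mapsto \sin(2\pi n\theta)$ on $[0,1]$. These functions all have the same distribution, and so the same nonzero quasi-norm in $L^p$. For all $k$ and $d$,
\[
 \Big| \sum_{j=1}^k \sin(2\pi jd\theta) \Big| \leq \frac{1}{|\sin(\pi d\theta)|}.
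\]
The distribution of the right-hand side does not depend on $d$, and this function lies in $L^p$ for every $p < 1$. After normalization, $f$ is an infinite sequence of unit vectors in $L^p$ with finite discrepancy.
\end{proof}

The function $1/|\sin(\pi\theta)|$ also belongs to weak $L^1$, so the discrepancy property fails in that space too. In $L^1$ itself, the sums in this example grow only logarithmically in $k$.

\section{Comments and questions}
\label{questions:section}

Finite cotype is necessary for the discrepancy property in every Banach space, since the first proof in Section~\ref{counter:section} makes no use of the lattice structure. We have shown that it is sufficient for Banach lattices, and we have established the property for all noncommutative $L^1$ spaces. Subspaces of these spaces inherit the property; examples are the Hardy space $H^1$ and the Sobolev spaces $W^{k,1}$. We have not characterized the property among all Banach spaces, and the following questions are left open:
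\begin{itemize}
 \item Does every Banach space of finite cotype have the discrepancy property? Test cases are the quotient $L^1/H^1$ and the nonreflexive spaces of nontrivial type.
 \item How fast must the discrepancy of $N$ unit vectors in $L^1$ grow? Our argument is effective, but it nests one tower-type construction inside another. In the other direction, Hilbert space embeds in $L^1$, so \cite[Example 1.5]{tao} gives sequences of discrepancy $O(\sqrt{\log N})$.
 \item Is there a simple explicit choice of $n$ and $P$ in Theorem~\ref{moment:thm}(3) when $p = 1$? In our proof the distribution of $P$ comes from a separation argument.
\end{itemize}

\end{document}
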